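# Consistent k-Median with Constant Recourse, or How to Move Centers Softly

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $k$-median clustering when clients are inserted and deleted over time. The goal is to keep a near-optimal solution while changing few centers. Constant recourse is known to be possible for $k$-center, but the best bounds we know of for $k$-median are amortized and grow with the instance. We show that constant recourse suffices.

Our algorithm, Softmax-Median, tracks clusters instead of center locations and draws each center from a softmax distribution that is stable in total variation. It places centers only on current clients and is always $(2+\varepsilon)$-approximate. Each update changes $O(\varepsilon^{-2}\log\varepsilon^{-1})$ centers in expectation. No algorithm with constant recourse beats the factor $2$.

If centers may be placed anywhere in the metric space, we obtain ratio $1+\varepsilon$ with recourse $O(\varepsilon^{-2})$, which is optimal for weighted clients. In polynomial time, the same recourse bounds hold with constant ratios. Constant ratio with constant recourse extends to $k$-means.

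## 1 Introduction

Clusterings are often maintained over changing data, and the systems that use them pay whenever a center moves. A facility has to be relocated, or a model has to be retrained. Lattanzi and Vassilvitskii [2017] therefore proposed to measure a clustering algorithm by its *recourse*, the number of centers it changes.

For $k$-center, Łącki et al. [2024] achieve a constant approximation with constant recourse under insertions and deletions. For $k$-median, the best guarantees known to us have amortized polylogarithmic recourse [Bhattacharya et al. 2024, 2025]. To the best of our knowledge, the following question has remained open:

> *Can a constant-factor $k$-median solution be maintained with a constant number of center changes per update?*

We answer it positively with an idea from committee voting. Kehne, Schmidt-Kraepelin, and Sornat [2025] observe that a greedy voting rule has slack between the candidates it must select and those it may select. They spread exponential weights over this slack. Every outcome then remains valid, while the distribution of outcomes barely reacts to a single voter. A coupling turns this stability into low recourse.

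Clustering has two kinds of slack that can be used in this way. Within a cluster, many clients would be acceptable centers. Over time, a clustering with spare centers remains acceptable for a whole window of updates. We randomize over both. The two fit together because a short window forces all good clusterings to nearly agree.

### 1.1 Our Approach and Results

Our algorithms call an offline $\alpha$-approximation and otherwise run in polynomial time. Throughout, $\alpha$ is a constant, and $\alpha=1$ is allowed if running time is ignored.

In Section 3, we present Softmax-Median, which keeps its centers on current clients. We also show that the factor $2$ in its ratio is unavoidable, and we extend the algorithm to $k$-means.

In Section 4, we allow centers anywhere in the metric space. This removes the factor $2$ and admits a deterministic variant. We then prove a matching lower bound on recourse.

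| Centers | Ratio | Recourse | Lower bound |
|---|---|---|---|
| On clients | $2\alpha+\varepsilon$ | $O(\varepsilon^{-2}\log\varepsilon^{-1})$, expected, every update | $\Omega(\beta^2k)$ for ratio $2-\beta$ |
| Anywhere | $\alpha+\varepsilon$ | $O(\varepsilon^{-2})$, expected, every update | $\Omega(\varepsilon^{-2})$ for ratio $1+\varepsilon$ |
| Anywhere | $\alpha+\varepsilon$ | $O(\varepsilon^{-2})$, deterministic, amortized | $\Omega(\varepsilon^{-2})$ for ratio $1+\varepsilon$ |

*Table 1: Summary of results. The ratios hold for every outcome of the random choices. No upper bound depends on $k$, the number of clients, their weights, or the aspect ratio.*

### 1.2 Related Work

*Consistent clustering.* With insertions only, Fichtenberger et al. [2021] obtain total recourse $k$ times a polylogarithmic factor. Chan et al. [2025] obtain a bound of this form with nearly the offline approximation ratio. With deletions as well, Bhattacharya et al. [2025] obtain a constant ratio, polylogarithmic amortized recourse, and update time $\tilde O(k)$. We improve the recourse and the ratio, but our update time is only polynomial.

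*Borrowed techniques.* From Fichtenberger et al. and Bhattacharya et al. we take the use of epochs with spare centers, and the counting of centers that two solutions have in common. Lemma 3.4 plays the role of the double-sided stability in the latter work. Those algorithms protect their centers by a procedure that passes through the distance scales, which we avoid by tracking clusters as distributions.

Lemma 3.3 is the bipoint rounding of Jain and Vazirani [2001]. Agreement between near-optimal clusterings of well-separated instances goes back to Ostrovsky et al. [2012]. The robustness of medians, used in Section 4, is classical [Lopuhaä and Rousseeuw 1991].

*Stability.* Softmax selection is the exponential mechanism of McSherry and Talwar [2007]. Its use with a cutoff and an ex-post guarantee, followed by a coupling over time, is taken from Kehne et al. [2025]. They couple entire committees, which costs a factor of $k$ in recourse. We couple each center separately.

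## 2 Preliminaries

### 2.1 Dynamic k-Median

Let $(X,d)$ be a finite metric space. A *client* $p$ has a location in $X$ and a weight $w(p)>0$. Several clients may share a location. For a set $P$ of clients and a set $S\subseteq X$ of centers, let
$$\operatorname{cost}(S,P)=\sum_{p\in P}w(p)\,d(p,S),\qquad \mathrm{OPT}_j(P)=\min_{|S|\le j}\operatorname{cost}(S,P).$$
We set $\mathrm{OPT}_0=\infty$.

Starting from $P_0=\emptyset$, each update inserts or deletes one client, which produces $P_t$. The algorithm responds with a set $S_t$ of at most $k$ centers, and its recourse at time $t$ is $|S_t\oplus S_{t-1}|$. It is *proper* if every center is the location of a current client. It is *$\gamma$-approximate ex post* if $\operatorname{cost}(S_t,P_t)\le\gamma\,\mathrm{OPT}_k(P_t)$ for all $t$ and all random choices. Bounds on expected recourse assume that the updates are fixed in advance.

Given $P$ and $j$, a deterministic offline algorithm returns a set $A_j$ of at most $j$ centers, with cost at most $\alpha\,\mathrm{OPT}_j(P)$. Local search [Arya et al. 2004] gives $\alpha=O(1)$ in polynomial time and reads only distances between current clients.

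**Observation 2.1.** *If $P$ and $P'$ differ by one client, then $\mathrm{OPT}_{j+1}(P')\le\mathrm{OPT}_j(P)$.*

Indeed, a deletion cannot raise the cost, and an inserted client can be given its own center.

### 2.2 Total Variation Distance and Clusterings

A *cluster* is a set $Q$ of clients. Let $\mu_Q$ be the distribution on $Q$ proportional to weight, and let $\mu_\emptyset$ be the point mass on a dummy element $\bot$. We compare clusters by the total variation distance $\tau(Q,Q')=d_{TV}(\mu_Q,\mu_{Q'})$. For nonempty clusters,
$$\tau(Q,Q')=1-\frac{w(Q\cap Q')}{\max(w(Q),w(Q'))}\le\frac{w(Q\oplus Q')}{w(Q)}.\tag{1}$$

A *clustering* $\mathcal Q$ is a partition of the clients. Its cost is $\sum_{Q\in\mathcal Q}\min_{x\in X}\operatorname{cost}(\{x\},Q)$. To compare two clusterings, we pad them with empty clusters to equal length. Then $\operatorname{dist}(\mathcal Q,\mathcal Q')$ is the minimum, over bijections between their clusters, of the sum of the distances $\tau$. Further padding does not change this value, and $\operatorname{dist}$ satisfies the triangle inequality.

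We use the optimal coupling in the sequential form of Kehne et al. [2025, Section 6].

**Lemma 2.2 (Coupling).** *Let $\pi,\pi'$ be distributions on a finite set, and let $x\sim\pi$. Keep $x$ with probability $\min(1,\pi'(x)/\pi(x))$, and otherwise redraw it proportionally to $(\pi'-\pi)_+$. The result has distribution $\pi'$ and differs from $x$ with probability $d_{TV}(\pi,\pi')$.*

## 3 A Consistent and Accurate Clustering Algorithm

Two natural approaches fail. Recomputing an optimal solution can move $\Omega(k)$ centers after a single update, as Theorem 4.3 will show. Waiting until the current solution becomes too expensive does not bound the recourse of single updates either.

For example, take $k$ distant groups and one outlier whose cost dwarfs that of all other clients. While the outlier is present, the mass of every group can drift away from its center without affecting the ratio much. Deleting the outlier then forces all $k$ centers to move at once.

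Centers must therefore follow their clusters continuously, but without reacting to every small change. This leads to our main result.

**Theorem 3.1.** *For $\varepsilon\in(0,1]$, Softmax-Median is proper and $2(1+\varepsilon)(\alpha+\varepsilon)$-approximate ex post. Its expected recourse at every update is $O(\varepsilon^{-2}\log(2/\varepsilon))$.*

Rescaling $\varepsilon$ gives the ratio $2\alpha+\varepsilon$ of Table 1.

### 3.1 Softmax Centers are Accurate and Stable

Fix a nonempty cluster $Q$, and let $c_Q(x)=\mathbb E_{z\sim\mu_Q}[d(x,z)]$. This quantity is a poor score for a stable rule, since one distant client can dominate it. We instead use the *regret*
$$\sigma_Q(x)=\mathbb E_{z\sim\mu_Q}\left[\frac{(c_Q(x)-c_Q(z))_+}{d(x,z)}\right],$$
where the fraction is $0$ if $d(x,z)=0$. By the triangle inequality, the fraction lies in $[0,1]$.

Set $\delta=\varepsilon/4$ and $a=(2/\delta)\ln(1/\delta)$, so that $e^{-a\delta}=\delta^2$. Define
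$$g(s)=(e^{-as}-\delta^2)_+,\qquad \pi_Q(p)\propto\mu_Q(p)\,g(\sigma_Q(p)).$$
Thus $\pi_Q$ is a softmax over the clients of regret below $\delta$. We let $\pi_\emptyset$ be the point mass on $\bot$, which stands for no center.

**Lemma 3.2.** *The distribution $\pi_Q$ is well defined and has the following properties.*

1. *Every $p$ in its support satisfies $c_Q(p)\le 2(1+\varepsilon)\min_{x\in X}c_Q(x)$.*
2. *For all clusters $Q'$, we have $d_{TV}(\pi_Q,\pi_{Q'})\le 15a\,\tau(Q,Q')$.*

*Proof.* Write $c=c_Q$, $\sigma=\sigma_Q$ and $\mu=\mu_Q$.

We first bound the normalizer $Z=\mathbb E_{p\sim\mu}[g(\sigma(p))]$. Since $\sigma(p)\le\Pr_{z\sim\mu}[c(z)<c(p)]$, we have $\Pr_{p\sim\mu}[\sigma(p)\le s]\ge s$ for all $s\in[0,1]$. As $g$ is nonincreasing and $\delta\le1/4$,
$$Z\ge\int_0^1g(s)\,ds=\frac{1-\delta^2-2\delta^2\ln(1/\delta)}{a}\ge\frac{3}{4a}.\tag{2}$$

For the first property, let $x$ minimize $c$. From $c(z)\le d(z,x)+c(x)$ we get $\mathbb E_z[c(z)]\le2c(x)$. Whenever $c(z)<c(p)$, we have $d(p,z)\le c(p)+c(z)\le2c(p)$. Hence
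$$c(p)-2c(x)\le\mathbb E_z[(c(p)-c(z))_+]\le2c(p)\,\sigma(p)\le2\delta\,c(p).$$
It follows that $c(p)\le2c(x)/(1-\varepsilon/2)\le2(1+\varepsilon)c(x)$.

For the second property, let $\tau=\tau(Q,Q')$ and $\sigma'=\sigma_{Q'}$. We may assume $3a\tau\le1$, since the claim is trivial otherwise. In particular, $Q'$ is nonempty.

The function $d(x,\cdot)-d(z,\cdot)$ takes values in $[-d(x,z),d(x,z)]$. Replacing $Q$ by $Q'$ therefore changes the fraction in the definition of regret by at most $2\tau$. Changing the distribution of $z$ adds at most $\tau$. So $|\sigma(x)-\sigma'(x)|\le3\tau$ for all $x\in X$.

The logarithm of $g(s)+\delta^2=e^{-a\min(s,\delta)}$ is $a$-Lipschitz in $s$. Thus
$$|g(\sigma(x))-g(\sigma'(x))|\le(e^{3a\tau}-1)\bigl(g(\sigma(x))+\delta^2\bigr)\le6a\tau\bigl(g(\sigma(x))+\delta^2\bigr).$$
Let $\nu$ and $\nu'$ be the unnormalized weights defining $\pi_Q$ and $\pi_{Q'}$. Since $g\le1$, we obtain $\|\nu-\nu'\|_1\le2\tau+6a\tau(Z+\delta^2)$. Using (2) and $a\delta^2\le3/4$,
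$$d_{TV}(\pi_Q,\pi_{Q'})\le\frac{\|\nu-\nu'\|_1}{Z}\le\tfrac83a\tau+6a\tau+6a\tau\le15a\tau.\qquad\square$$

It remains to maintain a good clustering that moves slowly in $\operatorname{dist}$.

### 3.2 Good Clusterings Nearly Agree

We start with a way of closing centers. All omitted proofs appear in the appendix.

**Lemma 3.3.** *Let $1\le i\le j\le l$ with $i<l$, and let $A,C\subseteq X$ be nonempty with $|A|\le i$ and $|C|\le l$. One can find $R\subseteq C$ with $|R|\le j$ in polynomial time such that*
$$\operatorname{cost}(R,P)\le\operatorname{cost}(C,P)+2\,\frac{l-j}{l-i}\operatorname{cost}(A,P).$$

The following parameter measures how little the exact value of $k$ matters. The *slack* of $P$ is
$$\ell(P)=\max\{j\in\{0,\dots,k-1\}:\ \mathrm{OPT}_{k-j}(P)\le2\,\mathrm{OPT}_{k+j}(P)\}.$$

**Lemma 3.4.** *One update changes $\ell(P)$ by at most $1$. Moreover, let $L=\ell(P)+1$ and suppose that $L<k$. Then $\Lambda=\mathrm{OPT}_{k-L}(P)/(8L)$ is positive, and $\mathrm{OPT}_{k-j}(P)\ge j\Lambda$ for all $L\le j<k$.*

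Beyond the slack, each center is thus worth about $\Lambda$, whereas a good clustering costs only $O(L\Lambda)$ in total. This leaves little room for two good clusterings to differ.

**Lemma 3.5.** *Let $\gamma\ge1$. Let $\mathcal Q$ and $\mathcal Q'$ be clusterings of $P$ with at most $k$ and $k+1$ nonempty clusters, respectively. If both cost at most $\gamma\,\mathrm{OPT}_{k-1}(P)$, then*
$$\operatorname{dist}(\mathcal Q,\mathcal Q')\le424\,\gamma\,(\ell(P)+1).$$

*Proof.* Let $L=\ell(P)+1$. The distance is at most $k+1$, so we may assume $L<k$. Take $\Lambda$ from Lemma 3.4 and set $K=8\gamma L$. Both clusterings then cost at most $K\Lambda$. Lemma 3.4 also gives the following fact.

$(*)$ If a nonempty set of at most $k-j$ centers costs at most $K\Lambda+j\Lambda/2$, then $j\le2K$.

Let $(Q_i)_{i\in I}$ and $(Q'_j)_{j\in J}$ be the nonempty clusters, with optimal centers $a_i$ and $b_j$. By $(*)$, we have $|I|\ge k-2K$. If $|I|=1$, then $k+1\le2K+2$ and we are done. Otherwise, let $n(i)\ne i$ index a center nearest to $a_i$, and let $D_i=d(a_i,a_{n(i)})$.

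*Few clusters are cheap.* Call $i$ *cheap* if $w(Q_i)D_i\le\Lambda/2$. Color the indices red or blue independently and uniformly. Let $Y$ consist of the cheap red indices $i$ for which $n(i)$ is blue. For some coloring, $Y$ contains at least a quarter of the cheap indices.

Close $a_i$ for each $i\in Y$ and send $Q_i$ to $a_{n(i)}$, which remains open. This adds at most $|Y|\Lambda/2$ to the cost, so $(*)$ gives $|Y|\le2K$. Hence at most $8K$ indices are cheap.

*Few clusters are noisy.* For $p\in Q_i\cap Q'_j$, let $m(p)=d(p,a_i)+d(p,b_j)$. For a set $Q$ of clients, let $M(Q)=\sum_{p\in Q}w(p)m(p)$, so that $M(P)\le2K\Lambda$. Call $i$ *noisy* if $M(Q_i)>\Lambda/4$. At most $8K$ indices are noisy. The set $G$ of indices that are neither cheap nor noisy therefore has size at least $k-18K$.

*Most clusters have a unique partner.* Let $B_i$ be the open ball of radius $D_i/2$ around $a_i$. These balls are pairwise disjoint. For $i\in G$, the weighted average of $m$ over $Q_i$ is below $D_i/2$, so $B_i$ contains some $b_j$.

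Since $|J|\le k+1$, at most $18K+1$ of these balls contain $b_j$ for two different indices $j$. We match each remaining $i\in G$ with its unique $j$. This gives at least $k-36K-1$ pairs.

*Partners are close.* Consider a matched pair $(i,j)$. A client in $Q_i\setminus Q'_j$ has its second center outside $B_i$. A client in $Q'_j\setminus Q_i$ has its first center at distance at least $D_i$ from $a_i$, while $b_j\in B_i$. In both cases $m(p)\ge D_i/2$. By (1),
$$\tau(Q_i,Q'_j)\le\frac{2\,(M(Q_i)+M(Q'_j))}{w(Q_i)D_i}\le\frac{4\,(M(Q_i)+M(Q'_j))}{\Lambda}.$$
These terms sum to at most $8M(P)/\Lambda\le16K$. After padding both clusterings to length $k+1$, at most $36K+2$ pairs remain, and each contributes at most $1$. The total is at most $53K=424\gamma L$. $\square$

### 3.3 Softmax-Median has Constant Recourse

The algorithm stores its clustering $\mathcal Q_t$ in $k$ slots. It occasionally rebuilds the clustering, leaving some slots empty for future insertions. Each rebuild happens at a random time within the window in which the old clustering is still good.

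**Algorithm 1: Softmax-Median**

1. Let $H\ge k$ be a power of two, and draw $U$ uniformly from $\{0,\dots,H-1\}$. Time $0$ is a rebuild.
2. At a rebuild at time $s$, compute the offline solutions $A_j$ for $P_s$ and do the following.
   - Let $\hat\ell_s$ be the largest $j\in\{0,\dots,k-1\}$ with $\operatorname{cost}(A_{k-j},P_s)\le2\alpha\operatorname{cost}(A_{k+j},P_s)$.
   - Let $q_s=\lfloor\varepsilon\hat\ell_s/(8\alpha^2)\rfloor$, and let $h_s$ be the largest power of two that is at most $q_s+1$.
   - If $q_s=0$, let $R=A_k$. Otherwise apply Lemma 3.3 to $A_{k-\hat\ell_s}$ and $A_{k+q_s}$ to obtain $R$ with $|R|\le k-q_s$.
   - Cluster $P_s$ by nearest center in $R$. Assign the clusters to slots by a bijection attaining $\operatorname{dist}(\mathcal Q_{s-1},\mathcal Q_s)$.
   - Schedule the next rebuild for the first $t>s$ with $t\equiv U\pmod{h_s}$.
3. At any other time, remove the deleted client from its cluster, or place the inserted client alone in an empty slot.
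4. Whenever the cluster in a slot changes from $Q$ to $Q'$, update its center by Lemma 2.2, applied to $\pi_Q$ and $\pi_{Q'}$.

The numbers $\hat\ell_s$, $q_s$ and $h_s$ depend only on $P_s$. In the analysis we regard them as defined at every time $s$.

**Lemma 3.6.** *For every $t$, the clustering $\mathcal Q_t$ has at most $k$ nonempty clusters and costs at most $(\alpha+\varepsilon)\mathrm{OPT}_k(P_t)$. Moreover, $\mathbb E[\operatorname{dist}(\mathcal Q_{t-1},\mathcal Q_t)]=O(1/\varepsilon)$.*

*Proof.* Let $\gamma=\alpha+\varepsilon$. Consider a rebuild at time $s$, and drop the subscript $s$. We claim that $\operatorname{cost}(R,P)\le\gamma\,\mathrm{OPT}_{k+q}(P)$.

This is immediate if $q=0$. Otherwise $\operatorname{cost}(A_{k-\hat\ell},P)\le2\alpha^2\mathrm{OPT}_{k+q}(P)$, because $q\le\hat\ell$. Lemma 3.3 then gives
$$\operatorname{cost}(R,P)\le\Bigl(\alpha+2\cdot\frac{2q}{\hat\ell+q}\cdot2\alpha^2\Bigr)\mathrm{OPT}_{k+q}(P)\le\gamma\,\mathrm{OPT}_{k+q}(P).$$

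At most $q$ updates are handled by Step 3 before the next rebuild. They never run out of slots and never increase the cost of the clustering. At each of these times $t$, Observation 2.1 gives $\mathrm{OPT}_{k+q}(P_s)\le\mathrm{OPT}_k(P_t)$. This proves the first statement.

Now fix $t\ge1$ and let $L_t=\ell(P_t)+1$. Without a rebuild at time $t$, only one cluster changes, and the distance is at most $1$.

With a rebuild, let $\mathcal Q'$ arise from $\mathcal Q_{t-1}$ by applying the update as in Step 3, using an extra slot if necessary. Its cost is at most $\gamma\,\mathrm{OPT}_k(P_{t-1})\le\gamma\,\mathrm{OPT}_{k-1}(P_t)$. Applying Lemma 3.5 to $\mathcal Q_t$ and $\mathcal Q'$ yields
$$\operatorname{dist}(\mathcal Q_{t-1},\mathcal Q_t)\le1+424\gamma L_t.\tag{3}$$

It remains to bound the probability of a rebuild. Call $s<t$ *eligible* if $t-s\le h_s$. The index $j=\ell(P_s)$ passes the test defining $\hat\ell_s$, so $\ell(P_s)\le\hat\ell_s$. Also $\hat\ell_s<8\alpha^2(q_s+1)/\varepsilon\le16\alpha^2h_s/\varepsilon$. For eligible $s$, Lemma 3.4 therefore gives
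$$L_t\le\hat\ell_s+h_s+1\le18\alpha^2h_s/\varepsilon.\tag{4}$$

Let $h^*$ be the smallest $h_s$ among eligible $s$. It does not depend on $U$. If a rebuild occurs at time $t$, then the preceding rebuild time $s$ is eligible and $t\equiv U\pmod{h_s}$. Since $h^*$ divides $h_s$, this implies $t\equiv U\pmod{h^*}$. That event has probability $1/h^*\le18\alpha^2/(\varepsilon L_t)$. Combining this with (3) proves the lemma. $\square$

*Proof of Theorem 3.1.* Every center lies in the support of $\pi_Q$ for the cluster $Q$ in its slot. So the algorithm is proper, and its ratio follows from Lemmas 3.2 and 3.6.

Conditional on $U$, the sequence of clusters in each slot is fixed. By induction, Lemma 2.2 shows that the center of each slot always has the distribution $\pi_Q$ of its current cluster. By Lemma 3.2, the conditional expected number of slots that change their center at time $t$ is at most $15a\operatorname{dist}(\mathcal Q_{t-1},\mathcal Q_t)$. Each such slot contributes at most $2$ to the recourse. Averaging over $U$ gives $O(a/\varepsilon)$, as claimed. $\square$

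The argument also covers $k$-means, which is the case $z=2$ of the following statement.

**Corollary 3.7.** *Fix $z\ge1$ and let clients pay $w(p)\,d(p,S)^z$. Given an offline constant-factor approximation, there is a proper algorithm that is $O(1)$-approximate ex post and has expected recourse $O(1)$ at every update.*

### 3.4 An Approximation Lower Bound

For proper algorithms, the factor $2$ cannot be improved. This remains true if the benchmark is also restricted to centers on clients.

**Theorem 3.8.** *Let $\beta\in(0,1]$. For infinitely many $k$, every proper algorithm that always stays within a factor $2-\beta$ of the best proper solution has amortized recourse $\Omega(\beta^2k)$. This holds even for unit weights.*

## 4 Improved Approximation via Relaxations

We now allow centers anywhere in $X$. We keep Steps 1–3 of Algorithm 1 and replace only Step 4.

### 4.1 Unrestricted Centers

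An exact median of a cluster remains nearly optimal while the cluster drifts a little. This slack lets us choose the moment of recentering at random.

For slot $i$, let $T_i(t)$ be the sum of the distances $\tau$ between its consecutive clusters up to time $t$. Set $\eta=\varepsilon/8$, and draw $\varphi$ uniformly from $[0,\eta)$, independently of $U$. Whenever $\lfloor(T_i(t)+\varphi)/\eta\rfloor$ changes, move the center of slot $i$ to a minimizer of $c_Q$ for its current cluster $Q$. An empty slot has no center. We call this algorithm Drift-Median.

**Theorem 4.1.** *For $\varepsilon\in(0,1]$, Drift-Median is $(1+\varepsilon)(\alpha+\varepsilon)$-approximate ex post. Its expected recourse at every update is $O(\varepsilon^{-2})$.*

### 4.2 A Deterministic Variant

Randomness is needed only to bound the recourse of individual updates. The amortized bound holds without it, and hence also against an adaptive adversary.

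**Theorem 4.2.** *There is a deterministic algorithm with the ratio of Theorem 4.1 whose total recourse over the first $N$ updates is $O(N\varepsilon^{-2})$, for every $N$.*

### 4.3 A Recourse Lower Bound

The quadratic dependence on $1/\varepsilon$ is necessary. In the construction, a single heavy client determines which of two locations is better in each of $\Theta(\varepsilon^{-2})$ clusters.

**Theorem 4.3.** *Let $\varepsilon\le1/240$ and $k=\lfloor(12\varepsilon)^{-2}\rfloor+1$. Every algorithm that is $(1+\varepsilon)$-approximate ex post has amortized recourse $\Omega(\varepsilon^{-2})$ on some sequence of weighted clients.*

## 5 Conclusion

Constant recourse suffices for dynamic $k$-median. With centers on clients, the best ratio attainable with constant recourse is $2$, up to an arbitrarily small additive term. With unrestricted centers and weighted clients, the optimal recourse for ratio $1+\varepsilon$ is $\Theta(\varepsilon^{-2})$.

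Several questions remain. Our bounds for individual updates hold in expectation, and we do not know whether a deterministic algorithm can change $O(1)$ centers at every update. We have not tried to combine constant recourse with update time $\tilde O(k)$. Finally, our clusterings depend on the history of updates. Is there a memoryless algorithm with a constant ratio and constant sensitivity?

## A Proofs Elided from Section 3

*Proof of Lemma 3.3.* If $|C|\le j$, return $C$. Otherwise map each center of $A$ to a nearest center of $C$, and let $C_0$ be the image. Every client satisfies $d(p,C_0)\le2d(p,A)+d(p,C)$.

Assign each client to a nearest center of $C$. Give each center the penalty $\sum2w(p)d(p,A)$, summed over its clients. Close the $|C|-j$ centers of $C\setminus C_0$ with the smallest penalties, and send their clients to $C_0$. The cost rises by at most the sum of the closed penalties. All penalties together sum to $2\operatorname{cost}(A,P)$, and the closed ones account for at most a fraction
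$$\frac{|C|-j}{|C|-|C_0|}\le\frac{|C|-j}{|C|-i}\le\frac{l-j}{l-i}$$
of this total. $\square$

*Proof of Lemma 3.4.* Let $P'$ differ from $P$ by one client, and suppose $j=\ell(P)\ge1$. By Observation 2.1,
$$\mathrm{OPT}_{k-j+1}(P')\le\mathrm{OPT}_{k-j}(P)\le2\,\mathrm{OPT}_{k+j}(P)\le2\,\mathrm{OPT}_{k+j-1}(P').$$
So $\ell(P')\ge\ell(P)-1$, and the first claim follows by symmetry.

For the second claim, the maximality of $\ell(P)$ gives $\mathrm{OPT}_{k-L}>2\,\mathrm{OPT}_{k+L}$. In particular $\Lambda>0$. For $L\le j<k$, apply Lemma 3.3 with sizes $k-j\le k-L\le k+L$ to obtain
$$\mathrm{OPT}_{k-L}\le\mathrm{OPT}_{k+L}+\frac{4L}{j+L}\mathrm{OPT}_{k-j}\le\frac12\mathrm{OPT}_{k-L}+\frac{4L}{j}\mathrm{OPT}_{k-j}.$$
Rearranging gives $\mathrm{OPT}_{k-j}\ge j\Lambda$. $\square$

*Proof of Corollary 3.7.* Run Algorithm 1 with $\varepsilon=1$. Use $d^z$ in all costs, but define $\pi_Q$ with $d$ as before. Observation 2.1 is unaffected. The rest of the analysis changes only in its constants, as follows.

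In Lemma 3.3, use the penalty $3^zw(p)\bigl(d(p,A)^z+d(p,C)^z\bigr)$ for each client. The conclusion becomes
$$\operatorname{cost}(R,P)\le\operatorname{cost}(C,P)+3^z\,\frac{l-j}{l-i}\bigl(\operatorname{cost}(A,P)+\operatorname{cost}(C,P)\bigr).$$
Consequently, Lemma 3.4 holds with $\Lambda=\mathrm{OPT}_{k-L}/(8\cdot3^zL)$. Likewise, a rebuild returns $R$ of cost $O(\mathrm{OPT}_{k+q})$.

In Lemma 3.5, take $K=8\cdot6^z\gamma L$, so that both clusterings cost at most $2^{-z}K\Lambda$. Call $i$ cheap if $w(Q_i)(2D_i)^z\le\Lambda/2$. After closing $Y$, the cost is still at most $K\Lambda+|Y|\Lambda/2$.

Next, set $m(p)=(d(p,a_i)+d(p,b_j))^z$, so that again $M(P)\le2K\Lambda$. Call $i$ noisy if $M(Q_i)>\Lambda/(2\cdot4^z)$. Every index that is not cheap satisfies $w(Q_i)(D_i/2)^z>\Lambda/(2\cdot4^z)$. The last two steps of the proof then apply with the threshold $(D_i/2)^z$ for $m(p)$, and they give distance $O(L)$. Hence Lemma 3.6 holds with a constant ratio.

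Finally, let $x$ be an optimal center of $Q$ for $d^z$, and let $r=(\mathbb E_{y\sim\mu_Q}[d(x,y)^z])^{1/z}$, which is at least $c_Q(x)$. By Lemma 3.2, every $p$ in the support of $\pi_Q$ satisfies $d(p,x)\le c_Q(p)+c_Q(x)\le5r$. By Minkowski's inequality, $p$ serves $Q$ at no more than $6^z$ times the optimal cost. $\square$

*Proof of Theorem 3.8.* Let $b=\lceil8/\beta\rceil$, let $m\ge4/\beta$ be an integer, and let $k=(b-1)m+1$. The space contains $bm$ *leaves* at mutual distance $2$, divided into groups $G_1,\dots,G_b$ of size $m$. It also contains one *hub* for each group. A hub is at distance $1$ from the leaves of its group, $3$ from other leaves, and $4$ from other hubs.

Every leaf permanently holds a client. In *state $i$*, there is one further client, at the hub of $G_i$. Opening this hub and all leaves outside $G_i$ costs $m$.

Let $F$ be the set of leaves without a center in the algorithm's solution in state $i$. Then $|F|\ge m-1$. Since the solution is proper,
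$$2|F|-|F\cap G_i|\le\operatorname{cost}\le(2-\beta)m.$$
This implies $|F|\le2m$ and $|F\cap G_i|\ge\beta m-2\ge\beta m/2$.

Cycling through all $b$ states takes $2b$ updates. During one cycle, at least $b\beta m/2$ distinct leaves lack a center at some time, and at most $2m$ lacked one at the start. So at least $b\beta m/2-2m\ge b\beta m/4$ centers are closed. Repeating the cycle forces amortized recourse $\Omega(\beta m)=\Omega(\beta^2k)$. $\square$

## B Proofs Elided from Section 4

*Proof of Theorem 4.1.* Consider a nonempty slot with current cluster $Q'$ and center $x$. The center was chosen to minimize $c_Q$ for an earlier cluster $Q$ in that slot. It has not been reset since, so the triangle inequality gives $\tau(Q,Q')<\eta$.

Fix any $y\in X$. The function $d(x,\cdot)-d(y,\cdot)$ has absolute value at most $d(x,y)$, and its mean under $\mu_Q$ is nonpositive. Hence
$$c_{Q'}(x)-c_{Q'}(y)\le2\eta\,d(x,y)\le2\eta\,\bigl(c_{Q'}(x)+c_{Q'}(y)\bigr).$$
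It follows that $c_{Q'}(x)\le\frac{1+2\eta}{1-2\eta}\,c_{Q'}(y)\le(1+\varepsilon)c_{Q'}(y)$. Together with Lemma 3.6, this proves the ratio.

Conditional on $U$, slot $i$ is reset at time $t$ with probability at most $(T_i(t)-T_i(t-1))/\eta$. The expected recourse is therefore at most $(2/\eta)\,\mathbb E[\operatorname{dist}(\mathcal Q_{t-1},\mathcal Q_t)]$, which is $O(\varepsilon^{-2})$ by Lemma 3.6. $\square$

*Proof of Theorem 4.2.* Set $\varphi=0$. After a rebuild at time $s$, schedule the next one for time $t=s+h_s$. The proof of the ratio is unchanged.

By (3) and (4), the rebuild at time $t$ moves the clustering by $O(h_s/\varepsilon)=O((t-s)/\varepsilon)$. Every other update moves it by at most $1$. Hence $\sum_iT_i(N)=O(N/\varepsilon)$. The total number of resets is at most $\sum_iT_i(N)/\eta=O(N\varepsilon^{-2})$. $\square$

*Proof of Theorem 4.3.* Let $\lambda=12\varepsilon\le1/20$ and $m=k-1=\lfloor\lambda^{-2}\rfloor$. For each $i\in[m]$, take a path $x_i,a_i,b_i,y_i$ with edge lengths $1,\lambda,1$, which we call a *gadget*. Join a hub $A$ to every $x_i$ and a hub $B$ to every $y_i$ by edges of length $1$. Let $X$ be the vertex set with the shortest-path metric.

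Place permanent clients of weight $1/2$ at each $a_i$ and $b_i$, and of weight $\lambda$ at each $x_i$ and $y_i$. One more client, of weight $m$, alternates between $A$ and $B$. Each move takes two updates.

Suppose this client is at $A$. The solution $\{A,b_1,\dots,b_m\}$ costs $V=\frac52\lambda m$. A $(1+\varepsilon)$-approximate solution $S$ therefore satisfies
$$\operatorname{cost}(S)\le V+\varepsilon V<V+\lambda^2m/4\le V+1/4.\tag{5}$$
In particular $A\in S$, since the heavy client would otherwise pay at least $m$.

Let $u$ be the number of gadgets with no center in $\{a_i,b_i\}$. Each of them costs at least $1$. Among the remaining gadgets, at most $u$ contain a second center, and each of the others costs at least $\frac52\lambda$. Thus $\operatorname{cost}(S)\ge V+u(1-5\lambda)$, and (5) forces $u=0$.

So $S$ consists of $A$ and exactly one of $a_i,b_i$ for each $i$. Choosing $a_i$ instead of $b_i$ moves $y_i$ from distance $1$ to distance $1+\lambda$, which costs an extra $\lambda^2$. By (5), fewer than $m/4$ gadgets use $a_i$.

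Symmetrically, when the heavy client is at $B$, fewer than $m/4$ gadgets use $b_i$. Every move of the heavy client therefore changes the center of more than $m/2$ gadgets. Repeating the moves forces amortized recourse $\Omega(m)=\Omega(\varepsilon^{-2})$. $\square$
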